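\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ms}{\mathsf{s}}
\newcommand{\mt}{\mathsf{t}}
\newcommand{\lb}{\bar{\lambda}}

\title[Heights on isogenous abelian varieties]{Heights and greatest common divisors\\ on isogenous abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

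\begin{document}

\begin{abstract}
Let $A_0$ be a principally polarized abelian variety of dimension $g \geq 3$ over a number field, with open adelic Galois image. We prove that, along the isogeny class of $A_0$, every Weil height on the moduli space $A_g$, or on a variety generically finite over it, is asymptotically proportional to the Faltings height. This contains an analogue for isogeny classes of the theorem of Bugeaud-Corvaja-Zannier on greatest common divisors. It also yields Silverman's limit formula for canonical heights over a base of dimension $g(g+1)/2$. In particular, the values of a non-torsion multisection of the universal family on the fibers isogenous to $A_0$ have canonical height comparable to the Faltings height. The proofs combine Hecke symmetries with arithmetic intersection theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjectures of Andr\'e, Pink, and Zannier describe the subvarieties of the moduli space $A_g$ of principally polarized abelian varieties, or of the universal family over it, that meet an isogeny orbit in a Zariski dense set. Zannier's version concerns the torsion points on the fibers isogenous to a fixed $A_0$. Special cases were proven by Pink \cite{Pink}, Orr \cite{Orr}, and Gao \cite{Gao}, and Dill \cite{Dill} established the part of Zannier's conjecture over $\Qb$ that concerns the generic fiber. Richard and Yafaev \cite{RY} then settled the case of $A_g$. Recent preprints treat the universal family over $\Qb$ \cite{Richard} and announce the Zilber-Pink conjecture for mixed Shimura varieties \cite{OAI}.

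These results say that certain numbers are non-zero, but they do not say how large the numbers are. Two questions of size arise at once. The first is the arithmetic form of unlikely intersections (see Chapter 2 of \cite{Zannier}): modulo how large an ideal can a point of the orbit lie on a subvariety of codimension two? The model is the theorem of Bugeaud, Corvaja, and Zannier \cite{BCZ} that $\log\gcd(a^n-1,b^n-1) = o(n)$ for multiplicatively independent integers $a,b \geq 2$, which was generalized in \cite{CZ} and \cite{Levin}. Silverman \cite{Sil05} related such bounds to Vojta's conjecture for blow-ups; for abelian surfaces, see the recent preprint \cite{AbSurf}. Campagna and Dill \cite{CD} studied the modular question for Hilbert class polynomials.

The second question is whether a section that avoids the torsion points also avoids the points of small height. Over a curve, Silverman's limit formula \cite{Sil83} gives the exact asymptotic behaviour of the canonical height. It rests on the fact that all heights on a curve are asymptotically proportional, which is false in higher dimension.

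In this article, we answer both questions for generic isogeny classes by showing that such a class behaves like a curve. Throughout, $g \geq 3$, $d = g(g+1)/2$, and $A_0$ is a principally polarized abelian variety of dimension $g$ over a number field that is \emph{Galois generic}, i.e.\ whose adelic Galois image is open in $\GSp_{2g}(\hat{\Z})$. This is the hypothesis of Pink's theorem in \cite{Pink}. By Serre \cite{Serre}, it just means $\End (A_0)_{\Qb} = \Z$ if $g$ is odd or equal to $6$.

Let $\Sigma$ be the set of $t \in A_g(\Qb)$ such that the corresponding abelian variety $A_t$ is isogenous to $A_0$. The least degree of an isogeny $A_0 \to A_t$ has the form $N(t)^g$ with $N(t) \in \mathbb{N}$, and $N$ takes each value finitely often. Let $h_F$ be the stable Faltings height, $A_g^\ast$ the Satake compactification, and $\lambda$ the ample $\Q$-line bundle of modular forms of weight one on $A_g^\ast$.

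\begin{thm}\label{thm:main}
Let $Y$ be an irreducible projective variety of dimension $d$ over $\Qb$ and let $\rho: Y \to A_g^\ast$ be a surjective morphism. Let $L$ be a line bundle on $Y$ and $h_L$ an associated Weil height. Then, for $y \in Y(\Qb)$ with $\rho(y) \in \Sigma$,
\[ \lim_{N(\rho(y)) \to \infty} \frac{h_L(y)}{h_F(A_{\rho(y)})} = \frac{L \cdot (\rho^\ast\lambda)^{d-1}}{(\rho^\ast\lambda)^d}. \]
\end{thm}

The denominator on the left has order of magnitude $\log N(\rho(y))$ by Proposition \ref{prop:growth}. No restriction is placed on the isogenies: their degrees may, for example, be powers of larger and larger primes.

For a closed subscheme $Z \subset A_g^\ast$, let $h_Z$ be the height with respect to the exceptional divisor of the blow-up along $Z$. As explained in \cite{Sil05}, $h_Z(t)$ is the normalized logarithm of the greatest common divisor of the values at $t$ of equations for $Z$, archimedean places included. The following case of Theorem \ref{thm:main} is proven first, in Section \ref{sec:gcd}.

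\begin{thm}\label{thm:gcd}
Let $Z \subset A_g^\ast$ be a closed subscheme of codimension at least two, defined over $\Qb$, and let $\epsilon > 0$. Then all but finitely many $t \in \Sigma$ satisfy $t \notin Z$ and
\[ h_Z(t) \leq \epsilon\, h_F(A_t). \]
\end{thm}

Concretely, let $F$ and $F'$ be Siegel modular forms of weight $w$ with algebraic coefficients whose divisors have no common component. Then there is essentially no cancellation in the quotient: the algebraic number $F(t)/F'(t)$ has height $(w+o(1))h_F(A_t)$ for $t \in \Sigma$.

In Section \ref{sec:spec}, we deduce the answer to the second question.

\begin{thm}\label{thm:spec}
Let $\mathcal{A} \to U$ be a principally polarized abelian scheme of relative dimension $g$ over an irreducible variety over $\Qb$, such that the natural morphism $\rho: U \to A_g$ is dominant and generically finite. Let $\sigma$ be a section and let $\hat{h}$ be the fiberwise canonical height. Then, for $y \in U(\Qb)$ with $\rho(y) \in \Sigma$, the limit
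\[ \lim_{N(\rho(y)) \to \infty} \frac{\hat{h}(\sigma(y))}{h_F(\mathcal{A}_y)} \]
exists. It is the canonical height of $\sigma$ over the function field $\Qb(U)$ with respect to $\lambda$, and it is positive unless $\sigma$ is torsion.
\end{thm}

For multisections of the universal family, this replaces the torsion points in Zannier's conjecture by all points of canonical height at most $\epsilon h_F$, for some $\epsilon > 0$. Nothing of the kind holds on all of $U$: since $d > g$, the section takes torsion values on a dense set \cite{ACZ}. For the same reason, its image is degenerate, and the height inequality of Dimitrov, Gao, and Habegger \cite{DGH} does not apply to it.

The theorems have limits. They are not effective as proven here, and we do not treat $g = 2$ or abelian varieties that are not Galois generic. Theorem \ref{thm:spec} says nothing about subvarieties of the universal family with positive-dimensional generic fiber.

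The proof has two main ideas. For Theorem \ref{thm:gcd}, suppose that the Hecke orbit of level $N$ of $A_0$ has a large greatest common divisor with $Z$. Hecke operators at an auxiliary prime transport this property to as many other base points as we like, with $Z$ replaced by translates of the same normalized degree. These base points lie on a curve whose degree is much smaller than their number. Two auxiliary sections, independent of $N$, then lead to a violation of the Hodge index theorem on the Hecke cover of that curve. To pass to covers $Y$, we use that the graph of a Hecke correspondence of large level contains large complete bipartite subgraphs. One side of such a subgraph produces an auxiliary section, and the other side produces more zeros than the section can have.

Along the way, we use the variational principle of Szpiro-Ullmo-Zhang \cite{SUZ} in Yuan's form \cite{Yuan}, sizes of formal germs in the spirit of Bost \cite{Bost}, and a zero estimate by Lelong numbers that goes back to Bombieri \cite{Bombieri}.

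\section{Preliminaries}\label{sec:prelim}

Varieties are defined over $\Qb \subset \mathbb{C}$. A sum $\sum_v$ runs over the places of a sufficiently large number field $K$, with weights $[K_v:\Q_v]/[K:\Q]$, and $|\cdot|_v$ extends a standard absolute value of $\Q$. An \emph{adelic constant} is a family $(c_v)$ of real numbers, almost all zero; its \emph{total} is $\sum_v c_v$.

We use adelic line bundles \cite{Zhang} with rational coefficients, written additively, and we divide heights and arithmetic intersection numbers by $[K:\Q]$. Pull-backs to blow-ups and covers are often not indicated. A real number $\kappa$ also denotes the trivial bundle with constant archimedean metrics and height $\kappa$. We write $\bar{L} \leq \bar{M}$ if a positive multiple of $\bar{M}-\bar{L}$ has a non-zero section of norm at most $1$ everywhere. This holds if $\bar{M}-\bar{L}$ is big, and it implies the same inequality for the intersection numbers with nef bundles. A line bundle generated by given sections $f_i$ carries the nef metric $\|f\|_v = |f|_v/\max_i|f_i|_v$. If $\bar{E}$ is a divisor $E$ on a curve with Green functions $\ell_{E,v}$, then
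\begin{equation}\label{eq:pairing}
\bar{E}\cdot\bar{L} = h_{\bar{L}}(E) + \sum_v \int \ell_{E,v}\, c_1(\bar{L})_v,
\end{equation}
the integrals being taken over the complex or Berkovich analytifications.

\begin{thm}\label{thm:ineq}
\begin{enumerate}
\item (Hodge index theorem, \cite{YZ}) On a smooth connected projective curve, the intersection pairing is negative semi-definite on integrable adelic line bundles of degree zero.
\item (Yuan, \cite{Yuan}) If $\bar{A}$ and $\bar{B}$ are nef on a projective variety of dimension $d$ and $\bar{A}^{d+1} > (d+1)\bar{A}^d\cdot\bar{B}$, then $\bar{A}-\bar{B}$ is big.
\item For $e \geq 2$ and $\epsilon > 0$, there is $\theta = \theta(e,\epsilon) > 0$ with the following property. Let $A$ and $B$ be nef and big classes on a projective variety of dimension $e$, or nef and big arithmetic divisors with continuous Green functions on a normal projective arithmetic variety of absolute dimension $e$. If $A^e \geq (1-\theta)B^e$ and $A^{e-1}\cdot B \leq (1+\theta)B^e$, then $A-(1-\epsilon)B$ is big.
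\end{enumerate}
\end{thm}

Part (3) follows from the Diskant inequality (Theorem F in \cite{BFJ}, Theorem A in \cite{Ikoma}). If all intersection numbers are divided by $B^e$ and $s$ is the largest number such that $A-sB$ is pseudo-effective, that inequality reads
\[ 0 \leq \left((A^{e-1}\cdot B)^{\frac{1}{e-1}}-s\right)^e \leq (A^{e-1}\cdot B)^{\frac{e}{e-1}}-A^e. \]

Let $G = \mathrm{Sp}_{2g}$ and let $\HH$ be the Siegel upper half space. For $n \geq 3$, let $\Gamma = \Gamma(n) \subset G(\Z)$ be the principal congruence subgroup and $\hat{\Gamma}$ its closure in $G(\hat{\Z})$. Let $S = S(n) = \Gamma\backslash\HH$. Its Satake compactification $S^\ast$ is normal, with boundary of codimension $g$. The \emph{level} $N(\alpha)$ of $\alpha \in \GSp_{2g}(\Q)^+$ is the similitude factor of its primitive integral multiple. We have $N(\alpha^{-1}) = N(\alpha)$ and $N(\alpha\beta) \leq N(\alpha)N(\beta)$. Up to multiplication by $G(\Z)$ on both sides, a primitive integral $\alpha$ of level $N$ equals
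\begin{equation}\label{eq:diag}
a = \diag(a_1,\hdots,a_g,N/a_1,\hdots,N/a_g), \qquad 1 = a_1 \mid a_2 \mid \cdots \mid a_g, \quad a_g^2 \mid N.
\end{equation}
Let $u_i^+(x)$ and $u_i^-(x)$ be the upper and lower unipotent matrices in the $i$-th standard copy of $\mathrm{SL}_2$ in $G$. Then
\[ au_i^+(x)a^{-1} = u_i^+(xa_i^2/N), \qquad au_i^-(x)a^{-1} = u_i^-(xN/a_i^2). \]
By strong approximation,
\begin{equation}\label{eq:strong}
\hat{\Gamma}\alpha\hat{\Gamma} \cap \GSp_{2g}(\Q) = \Gamma\alpha\Gamma.
\end{equation}

The Hecke correspondence $T_\alpha = (\Gamma\cap\alpha^{-1}\Gamma\alpha)\backslash\HH$ has two finite \'etale maps $\ms: \tau \mapsto \tau$ and $\mt: \tau \mapsto \alpha\tau$ to $S$. They have the same degree, are defined over $\Q^{\mathrm{ab}}$, and extend to finite maps of the Satake compactifications. We write $T_\alpha(s)$ for the multiset $\mt(\ms^{-1}(s))$, and also $T_\alpha$ for the corresponding averaging operator on functions on $\Gamma\backslash G(\mathbb{R})$.

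\begin{thm}\label{thm:siegel}
\begin{enumerate}
\item (\cite{COU}, \cite{EO}) For bounded continuous $f$ on $\Gamma\backslash G(\mathbb{R})$, the functions $T_\alpha f$ converge pointwise to the mean of $f$ as $N(\alpha) \to \infty$. Hence $T_\alpha(s)$ equidistributes in $S$ for each $s$, and $T_\alpha$ converges weakly on $L^2$ to the projection onto the constants.
\item (\cite{Hain}, Section 3) We have $H^1(S,\Q) = 0$ and $H^2(S,\Q) = \Q\lambda$. Hence $\Pic S$ is finitely generated and $(\Pic S)\otimes\Q = \Q\lambda$.
\item (\cite{BMS}) Every connected finite \'etale cover of $S$ is dominated by some $S(n')$.
\end{enumerate}
\end{thm}

By (1), a given proper closed subset of $S \times S$ does not contain the image of $T_\alpha$ once $N(\alpha)$ is large.

Let $t_0 \in S(\Qb)$ lie above $A_0$. As $\End(A_0)_{\Qb} = \Z$, all isogenies $A_0 \to A_t$ respect the polarizations up to a scalar. So every point of $S$ above $t \in \Sigma$ lies in $T_\alpha(t_0)$ for some $\alpha$ with $N(\alpha) = N(t)$. The next lemma is Pink's argument from \cite{Pink}.

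\begin{lem}\label{lem:galois}
Let $K$ be a number field and let $n$ be sufficiently divisible. Then, for every $t_0$ above $A_0$ and every $\alpha$, the points of $T_\alpha(t_0)$ are conjugate over $K\Q^{\mathrm{ab}}$. Furthermore, a proper closed subset of $A_g$ contains only finitely many points of $\Sigma$.
\end{lem}

\begin{proof}
We may assume that $A_0$ is defined over $K$, and we choose $n$ such that the image of $\Gal(\Qb/K)$ contains $\hat{\Gamma}$. The automorphisms that map into $\hat{\Gamma}$ fix $\Q^{\mathrm{ab}}$ and $t_0$, and they act by translation on $\ms^{-1}(t_0) \simeq \hat{\Gamma}/(\hat{\Gamma}\cap\alpha^{-1}\hat{\Gamma}\alpha)$. This gives the first claim. A closed subset defined over $K$ that meets the image of $T_\alpha(t_0)$ therefore contains it. For large $N(\alpha)$, this contradicts equidistribution.
\end{proof}

Fix modular forms $f_0,\hdots,f_r$ of level one and weight $c$ that embed the minimal compactification over $\Z$ (Theorem V.2.3 in \cite{FC}). They define a nef adelic line bundle $\lb$, with height $h_\lambda$. At the finite places, its metric is the one given by semiabelian models. By Section V.4 of \cite{FC},
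\begin{equation}\label{eq:faltings}
h_F(A_t) = h_\lambda(t) + O(\log(2+h_\lambda(t))).
\end{equation}
On $T_\alpha^\ast$, we abbreviate $\lb_\ms = \ms^\ast\lb$ and $\lb_\mt = \mt^\ast\lb$.

\begin{lem}\label{lem:iota}
Let $N = N(\alpha) \geq 2$. There is an isomorphism $\iota: \lambda_\mt \to \lambda_\ms$ on $T_\alpha^\ast$ whose norm lies in $[|N|_v^g,1]$ for finite $v$ and in $[N^{-C},N^C]$ for infinite $v$, where $C$ does not depend on $\alpha$ or $n$. In particular, $\lb_\mt \leq \lb_\ms + C\log N$.
\end{lem}

\begin{proof}
Let $\iota$ be the pull-back of differentials under the universal isogeny of degree $N^g$. It extends over the boundary by normality. The isogeny divides multiplication by $N$, which settles the finite places. For the Petersson metrics, $\iota$ has norm $N^{g/2}$. On Siegel's fundamental domain, $\max_i|f_i|$ is bounded above and below. So the ratio of the Petersson metric to our metric is comparable to $y(\tau)^{1/2}$, where $y(\tau) = \max_{\gamma \in G(\Z)}\det\mathrm{Im}(\gamma\tau)$. Every primitive integral similitude is an integral block triangular matrix times an element of $G(\Z)$. Therefore $N^{-g} \leq y(\alpha\tau)/y(\tau) \leq N^g$, and the lemma follows.
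\end{proof}

Finally, let $B$ be a proper closed subset of $S^\ast$ or of $S^\ast \times S^\ast$. On the product, $\lambda$ denotes the sum of the two pull-backs. We choose non-zero sections $G_j$ of a multiple $c_B\lambda$ with common zero locus $B$ and set $\ell_{B,v} = -\log\max_j\|G_j\|_v$, made non-negative by adding an adelic constant. On the normalized blow-up of the ideal $(G_j)$, this defines an effective adelic divisor
\[ \bar{E}_B = \bar{Q}-\bar{P}, \qquad \bar{Q} = c_B\lb + O(1), \]
where $\bar{P}$ and $\bar{Q}$ are nef and $P$ is generated by the $G_j$. Its height is $h_B$. Other equations change $h_B+1$ by a bounded factor at most, so the scheme structure of $Z$ is irrelevant in Theorem \ref{thm:gcd}.

\section{Two estimates along the isogeny class}\label{sec:estimates}

We first determine the order of magnitude of the Faltings height. For elliptic curves, this was done by Szpiro and Ullmo \cite{SU}. That the height tends to infinity is known from the work of Kisin and Mocz \cite{KM}.

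\begin{prop}\label{prop:growth}
For $t \in \Sigma$ and $N = N(t)$, we have
\[ \tfrac{1}{5}\log N - O(1) \leq h_F(A_t) \leq \tfrac{g}{2}\log N + O(1). \]
\end{prop}

\begin{proof}
Let $\varphi: A_0 \to A_t$ have degree $N^g$. Faltings's formula (Lemma 5 in \cite{Faltings}) says that
\begin{equation}\label{eq:isogenyformula}
h_F(A_t)-h_F(A_0) = \sum_{v \mid N}\left(\log\|\varphi^\ast\|_v - \tfrac{g}{2}\log|N|_v\right),
\end{equation}
where $\varphi^\ast$ is the induced map on $\lambda$. The upper bound follows.

Fix a prime $p \mid N$, an embedding $\Qb \subset \mathbb{C}_p$, and a generator of $\Z_p(1)$. For an abelian variety $A$ over $\Qb$, let $\omega_A$ be the lattice of invariant differentials of its semiabelian model over $\mathcal{O}_{\mathbb{C}_p}$. The Hodge-Tate map $\Hom(T_pA,\mathcal{O}_{\mathbb{C}_p}) \to \omega_A$ is functorial, and its cokernel is killed by $p^{2/(p-1)}$. This is Th\'eor\`eme II.1.1 in \cite{Fargues}, applied to the dual of the $p$-divisible group of the Raynaud extension; the Tate module of that $p$-divisible group is a direct summand of $T_pA$. The $g$-th exterior power of the map is a vector $x_A \in \bigwedge^g T_pA \otimes \det\omega_A$ with $p^{-2g/(p-1)} \leq \|x_A\| \leq 1$, and it represents a Lagrangian subspace of $T_pA\otimes\mathbb{C}_p$. By functoriality,
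\[ \|\varphi^\ast\| \geq \|\varphi^\ast\|\,\|x_{A_t}\| = \left\|\textstyle\bigwedge^g(T_p\varphi)\,x_{A_0}\right\|. \]

In a fixed symplectic basis $(e_i)$ of $T_pA_0$ and a suitable basis of $T_pA_t$, we have $T_p\varphi = ak$ with $a$ as in \eqref{eq:diag} and $k \in G(\Z_p)$. Scale $x_{A_0}$ to a vector $x$ of norm one and let $P(k)$ be the coefficient of $e_1\wedge\cdots\wedge e_g$ in $kx$. As $|a_1\cdots a_g|_p \geq |N|_p^{(g-1)/2}$, the summand in \eqref{eq:isogenyformula} is at least
\[ \tfrac{1}{2}\log|N|_p^{-1} + \log|P(k)|_p - \tfrac{2g\log p}{p-1}. \]
It is also at least $-\frac{g}{2}\log|N|_p^{-1}$.

We average over the conjugates of $\varphi$ over a field of definition of $A_0$. Then $k$ is distributed in $G(\Z_p)$ with bounded density, and uniformly if $p$ is large. Since $G$ acts transitively on Lagrangian subspaces, $P$ and its reduction are non-zero polynomials of degree $g$ on $G$. For large $p$, we therefore have $|P(k)|_p = 1$ with probability $1-O(1/p)$. For each of the finitely many other $p$, only finitely many $P$ occur, one for each $p$-adic embedding of the field of definition, and their zero sets have measure zero. So in all cases $|P(k)|_p \geq c_p > 0$ with probability at least $1-\frac{1}{2(g+1)}$, where $c_p = 1$ for large $p$. Thus \eqref{eq:isogenyformula} is at least
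\[ \tfrac{1}{4}\log N - \sum_{p \mid N}\tfrac{2g\log p}{p-1} - O(1) \geq \tfrac{1}{5}\log N - O(1). \qedhere \]
\end{proof}

In view of \eqref{eq:faltings}, we have $h_\lambda(t) \sim h_F(A_t) \asymp \log N(t)$ on $\Sigma$.

The second estimate concerns the radii of convergence of the branches of $T_\alpha$. Fix $t_0 \in S(\Qb)$ above $A_0$ and \'etale coordinates $z = (z_1,\hdots,z_d)$ on $S$, centered at $t_0$.

\begin{lem}\label{lem:radii}
Let $\rho: Y \to A_g^\ast$ be as in Theorem \ref{thm:main} and let $\mathcal{F}$ be a finite set of non-zero rational functions on $Y$. There is a constant $C$ with the following property. Let $N = N(\alpha)$ be large, let $x \in \ms^{-1}(t_0)$, and let $y \in Y$ have the same image in $A_g$ as $\mt(x)$. Then there are radii $r_v \in (0,1]$, almost all equal to $1$, with $\sum_v\log(1/r_v) \leq C\log N$, such that for each $v$:
\begin{enumerate}
\item the polydisc $|z|_v < r_v$ lifts analytically to $T_\alpha$ with center $x$, and the resulting map $\mt$ from the polydisc to $A_g$ lifts to $Y$ with center $y$;
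\item along this lift, each $f \in \mathcal{F}$ is analytic and $|f|_v/|f(y)|_v$ equals $1$ if $v$ is finite, and lies in $[1/2,2]$ if $v$ is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
Say that a tuple of power series $\sum_I c_Iz^I$ over a number field has \emph{size} at most $b$ if there are $r_v \in (0,1]$, almost all $1$, with $\sum_v\log(1/r_v) \leq b$ and $|c_I|_v \leq r_v^{-|I|}$ for all $I \neq 0$. The usual majorant estimates give three rules. Under composition, sizes add up to $O(1)$. The inverse of an invertible germ of size $b$ has size $O(1+b)$. The expansion at a point $P$ of a fixed morphism of smooth affine varieties, in fixed \'etale coordinates, has size $O(1+h(P))$.

Let $\mathcal{A} \to S$ be the universal family. Multiplication by $nN$ is obtained by composing $O(\log N)$ copies of the maps $(P,Q) \mapsto (P,2Q)$ and $(P,Q) \mapsto (P,P+Q)$ of $\mathcal{A}\times_S\mathcal{A}$. Cover the fiber over $t_0$ by finitely many \'etale charts. Its torsion points have bounded height, so the germ of $[nN]$ at any of them has size $O(\log N)$. By inversion, the sections of $\mathcal{A}[nN]$ through a basis of $A_0[nN]$ have size $O(\log N)$. Hence $\mathcal{A}[nN]$, and with it the cover $\ms$, splits over polydiscs with $\sum_v\log(1/r_v) = O(\log N)$.

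By Lemma \ref{lem:galois}, we may assume that $y$ lies in any prescribed dense open subset of $Y$. In particular, $f_0(\mt(x)) \neq 0$. Choose $i$ with $f_i(t_0) \neq 0$ and shrink the polydiscs, at cost $O(1)$, so that $\|f_i\|_v$ is constant on them, up to a factor $2$ if $v$ is infinite. The functions $\psi_j = \iota(f_j\circ\mt)/f_i$ are analytic on the polydiscs and satisfy $\max_j|\psi_j|_v = \|\iota\|_v^c/\|f_i\|_v$. By Lemma \ref{lem:iota} and the bound $h_\lambda(\mt(x)) = O(\log N)$, we get $|\psi_j/\psi_0(0)|_v \leq M_v$ with $M_v \geq 1$ and $\sum_v\log M_v = O(\log N)$. By Cauchy's inequality, the $\psi_j/\psi_0(0)$ have size $O(\log N)$. So do their quotients $(f_j/f_0)\circ\mt$.

The three rules now show that the coordinates on an affine open subset of $Y$ that is \'etale over $A_g$, and the functions $f \in \mathcal{F}$, have expansions in $z$ of size $O(\log N)$. The values $f(y)$ are non-zero and have height $O(\log N)$. Multiplying $r_v$ by $\prod_{f}\min\{1,|f(y)|_v\}$, and by a small constant if $v$ is infinite, gives (2).
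\end{proof}

\section{Greatest common divisors with isogenies}\label{sec:gcd}

In this section, we prove Theorem \ref{thm:gcd}. We first show, in Proposition \ref{prop:generic}, that greatest common divisors are negligible for a generic base point, even if the target varies with that point. The main work is then to pass from a generic base point to $t_0$.

\begin{lem}\label{lem:average}
Let $r \in \{1,2\}$, let $B \subset (S^\ast)^r$ be closed of codimension at least two, and let $\epsilon > 0$. There is $m$ with the following property. Let $\gamma_1,\hdots,\gamma_m \in G(\Q)^r$ be such that all components of $\gamma_i\gamma_j^{-1}$ have level at least $m$ for $i \neq j$. Let $S' = S(n')$ be such that each $\gamma_i$ induces a map $(S')^r \to S^r$. Then $\epsilon\lambda - \frac{1}{m}\sum_i\gamma_i^\ast E_B$ is big on a blow-up of $(S'^\ast)^r$.
\end{lem}

\begin{proof}
Let $\beta \geq 0$ be the Fubini-Study form of $P = c_B\lambda - E_B$. Let $\omega = \omega_1+\cdots+\omega_r$ be the Chern form of the Petersson metric on $\lambda$. This metric is good in Mumford's sense, so integrals of products of $\beta$ and the $\omega_i$ compute the corresponding intersection numbers (Theorems 1.4 and 3.1 in \cite{Mumford}).

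We view $\beta$ as an integrable function on $(\Gamma\backslash G(\mathbb{R}))^r$ with values in the Hermitian forms on one tangent space of $\HH^r$. Its mean is invariant under the isotropy group, so it is a linear combination of the $\omega_i$. Since $B$ has codimension at least two, $E_B$ has intersection number zero with all monomials in the pull-backs of $\lambda$. The mean is therefore $c_B\omega$.

Write $\beta - c_B\omega$ as the sum of a bounded function of mean zero and a function of small $L^1$-norm. The inner product of the $i$-th and $j$-th translates of the first summand is a matrix coefficient of the Hecke operator of $\gamma_i\gamma_j^{-1}$. By Theorem \ref{thm:siegel}(1), it is small for $i \neq j$ and large $m$. So the semi-positive form $\frac{1}{m}\sum_i\gamma_i^\ast\beta$ is as close as we like to $c_B\omega$ in $L^1$, for the invariant probability measure on $(S')^r$.

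Integrating its top power, we find that the nef class $A = \frac{1}{m}\sum_i\gamma_i^\ast P$ satisfies $A^{rd} \geq (1-\theta)(c_B\lambda)^{rd}$, where $\theta > 0$ is as small as we like. Also $A^{rd-1}\cdot c_B\lambda \leq (c_B\lambda)^{rd}$, because $c_B\lambda - A$ is effective. Theorem \ref{thm:ineq}(3) shows that $A-(c_B-\epsilon)\lambda$ is big, as claimed.
\end{proof}

We now set up the Hecke symmetry at the prime $2$. Let $\alpha$ run through a sequence of primitive integral similitudes such that
\begin{equation}\label{eq:sequence}
N = N(\alpha) \text{ is odd}, \qquad N \to \infty, \qquad \alpha \to \alpha_\infty \text{ in } \GSp_{2g}(\Z_2).
\end{equation}
Let $\Delta \subset G(\Z[1/2])$ be the group of matrices that are congruent to $1$ modulo the odd part of $n$. It is dense in $G(\mathbb{R})$ and in $G(\Q_2)$. For $\gamma \in \Delta$, choose $\gamma' \in \Delta$ such that $\gamma'\alpha_\infty\gamma^{-1}\alpha_\infty^{-1}$ lies in the $2$-adic factor of $\hat{\Gamma}$. We call $\gamma'$ a \emph{partner} of $\gamma$. By \eqref{eq:strong}, we have $\gamma'\alpha\gamma^{-1} \in \Gamma\alpha\Gamma$ far enough in the sequence.

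Let $\Gamma' = \Gamma(2^en)$ satisfy $\gamma\Gamma'\gamma^{-1} \subset \Gamma$; the same then holds for $\gamma'$. Let $S'$ and $T'_\alpha$ be formed with $\Gamma'$. We obtain a map
\begin{equation}\label{eq:symmetry}
[\gamma]: T'_\alpha \to T_\alpha \quad\text{with}\quad \ms\circ[\gamma] = \gamma\circ\ms, \quad \mt\circ[\gamma] = \gamma'\circ\mt.
\end{equation}
Since $N$ is odd and the closures of $\Gamma$, $\Gamma'$, and $\gamma\Gamma'\gamma^{-1}$ agree away from $2$, this map identifies $\ms: T'_\alpha \to S'$ with the base change of $\ms: T_\alpha \to S$ along $\gamma: S' \to S$.

\begin{prop}\label{prop:generic}
Let $B \subset S^\ast\times S^\ast$ be closed of codimension at least two and let $\epsilon > 0$. There is a rational number $R > 0$ such that, far enough in the sequence \eqref{eq:sequence},
\[ R\,(\ms,\mt)^\ast\bar{E}_B \leq \lb_\ms + R\epsilon\log N \]
on a blow-up of $T_\alpha^\ast$.
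\end{prop}

\begin{proof}
Write $\bar{E} = \bar{Q}-\bar{P}$ for the pull-back of $\bar{E}_B$, and set $D = \deg\ms$ and $\bar{\Lambda} = \lb_\ms+\log N$. By Lemma \ref{lem:iota}, all top intersection numbers of $\bar{P}$, $\bar{Q}$, $\lb_\mt$, and $\bar{\Lambda}$ are $O(D\log N)$. Those of the underlying line bundles are $O(D)$. We claim that
\begin{equation}\label{eq:firstorder}
\bar{E}\cdot\bar{\Lambda}^d = o(D\log N).
\end{equation}

Let $\theta > 0$. Apply Lemma \ref{lem:average} with $\theta$ in place of $\epsilon$ to the pairs $(\gamma_i,\gamma_i')$, where $\gamma_i = u_1^+(i/2^k)$ for a large $k$ and $\gamma_i'$ is a partner. This is possible since $\gamma_i'\gamma_j'^{-1}$ and $\gamma_i\gamma_j^{-1}$ have the same level. The lemma gives a fixed section on a blow-up of $S'^\ast\times S'^\ast$, which does not vanish identically on $T'_\alpha$ for large $N$. Hence
\[ \frac{1}{m}\sum_i[\gamma_i]^\ast\bar{E} \leq \theta(\lb_\ms+\lb_\mt)+O(1) \]
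on a blow-up of $T'^\ast_\alpha$. We intersect with $\bar{\Lambda}^d$. The bundles $\bar{\Lambda}$ and $[\gamma_i]^\ast\bar{\Lambda}$ differ only in their metrics, by at most an adelic constant independent of $\alpha$. Replacing one by the other thus changes the $i$-th term by $O(D)$. Each $[\gamma_i]$ has degree $[\Gamma:\Gamma']$, as does the natural map $T'_\alpha \to T_\alpha$. The projection formula gives $\bar{E}\cdot\bar{\Lambda}^d \leq C\theta D\log N+O(D)$ with $C$ independent of $\theta$. This proves \eqref{eq:firstorder}.

Now let $R \leq \min\{1,1/\epsilon\}$, $\bar{\Lambda}_R = \lb_\ms+R\epsilon\log N$, and $\bar{A} = \bar{\Lambda}_R+R\bar{P}$. Then $\bar{E}\cdot\bar{\Lambda}_R^d \leq \bar{E}\cdot\bar{\Lambda}^d$, and
\begin{align*}
\bar{A}^{d+1}-(d+1)\bar{A}^d\cdot R\bar{Q} &\geq \bar{\Lambda}_R^{d+1}-(d+1)R\,\bar{E}\cdot\bar{\Lambda}_R^d-C'R^2D\log N \\
&\geq \left(c'R\epsilon-C'R^2-o(1)\right)D\log N
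\end{align*}
with $c',C' > 0$ independent of $R$ and $\alpha$. We choose $R$ small and apply Theorem \ref{thm:ineq}(2).
\end{proof}

The last ingredient is a supply of curves of low degree through many points.

\begin{lem}\label{lem:curves}
Let $\Xi \subset S(\Qb)$ be Zariski dense and let $\epsilon > 0$. There is a finite non-empty subset of $\Xi$ whose pre-image $J$ in any cover $S' = S(n')$ of $S$ has the following property. There is a $(d-1)$-dimensional irreducible family of smooth connected complete curves $C_u \subset S'$, with Zariski dense union, such that $J \subset C_u$ and $\lambda\cdot C_u \leq \epsilon|J|$.
\end{lem}

\begin{proof}
Fix a finite morphism $S^\ast \to \PP^d$ given by sections of a multiple of $\lambda$. The ideal sheaf of the grid $\{1,\hdots,q\}^d$ is $dq$-regular, so the same is true for $q^d$ general points of $\PP^d$. We can take these to be images of points of $\Xi$, and to lie outside the branch locus and the image of the boundary. The forms of degree $dq+1$ through them embed the blow-up of $\PP^d$ in them.

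Choose $d$ general such forms. They define a rational map $S'^\ast \dashrightarrow \PP^{d-1}$, and we let $C_u$ be the closure of its general fiber. By Bertini's theorems, $C_u$ is smooth and connected, contains $J$, and misses the boundary. We have $\lambda\cdot C_u = O(q^{d-1}\deg(S'/S))$ and $|J| = q^d\deg(S'/S)$, so it suffices to take $q$ large.
\end{proof}

We can now prove Theorem \ref{thm:gcd}.

\begin{proof}[Proof of Theorem \ref{thm:gcd}]
Suppose that the theorem is false. By Lemma \ref{lem:galois} and Proposition \ref{prop:growth}, there are $\eta > 0$ and a sequence of $t \in \Sigma$ with $N = N(t) \to \infty$ and $h_Z(t) \geq \eta\log N$. Choose $n$ as in Lemma \ref{lem:galois} for a field of definition of the equations of $Z$, and pull $Z$ back to $S^\ast$. After passing to a subsequence, there are a fixed $t_0 = \Gamma\tau_0$ above $A_0$ and matrices $\alpha$ of the form \eqref{eq:diag} such that
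\begin{equation}\label{eq:assumption}
h_Z \geq \eta\log N \quad\text{at every point of } T_\alpha(t_0).
\end{equation}

\emph{Case 1: The power of $2$ dividing $N$ is unbounded.}

Let $\epsilon > 0$ and apply Lemma \ref{lem:average} with $r = 1$, $B = Z$, and $\gamma_i = u_1^+(ni/2^k)$ for a large $k$. If $2^k \mid N$, then $\gamma_i\alpha = \alpha u_1^+(niN/2^k) \in \alpha\Gamma$. So each $\gamma_i$ maps the point $t' = \Gamma(n')\alpha\tau_0 \in S'$ into $T_\alpha(t_0)$. The height attached to a big class is bounded below outside a proper closed subset, which $t'$ avoids for large $N$. Hence $\eta\log N \leq \epsilon h_\lambda(t')+O(1)$. For small $\epsilon$, this is a contradiction.

\emph{Case 2: The power of $2$ dividing $N$ is bounded.}

Passing to a subsequence, we may assume that the $2$-primary part of the kernel of the minimal isogeny is fixed. We replace $A_0$ by the quotient by this subgroup and make the above choices again. After passing to a further subsequence, we have \eqref{eq:sequence} and \eqref{eq:assumption}.

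Let $\Theta$ be a large integer. Constants $C$ and $C_0$ will depend only on $Z$, $n$, and $t_0$, and not on $\Theta$. The symbols $O$ and $o$ may depend on $\Theta$ and on everything constructed from it, but not on $\alpha$ or on the parameter $u$ chosen in Step 3.

\emph{Step 1: Transport to many base points.}
Apply Lemma \ref{lem:curves} to the image of $\Delta\tau_0$ in $S$, with $\epsilon = \Theta^{-9}$, and take $S' = S(2^en)$ with $e$ large. Since $\Gamma'$ is normal in $\Gamma \subset \Delta$, there is for every $j \in J$ an element $\gamma_j \in \Delta$ that induces a map $S' \to S$ sending $j$ to $t_0$. Let $\gamma_j'$ be a partner, and let $\bar{E}_j = \gamma_j'^\ast\bar{E}_Z$, with Green functions $\ell_{Z}\circ\gamma_j'$. Set $\delta = \lambda\cdot C_u$, so that
\[ \delta \leq \Theta^{-9}|J|. \]
On $C_u$, let $\bar{H} = \lb/\delta$. It has degree one.

\emph{Step 2: Two auxiliary sections.}
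We work on $C_\xi\times S'^\ast$, where $\xi$ is the geometric generic point of the parameter space. Let $V$ be the intersection number $\lambda^d$ on $S'^\ast$. For rational $a \geq c_Z$ and $b > 0$ and for large and divisible $k$, the bundle $k(bH+a\lambda)$ has a space of sections of dimension asymptotic to $a^dbVk^{d+1}/d!$.

Expand a section at $j \in J$ in a local parameter $z_j$ of the curve. The coefficients are sections of $ka\lambda$ on $S'^\ast$. We call the section \emph{admissible} if, for every $j \in J$, its first $k$ coefficients are sections of $k(a\lambda-E_j)$. The class $a\lambda-E_j$ is nef. Since $E_Z\cdot\lambda^{d-1} = 0$ and $\gamma_j'^\ast\lambda \simeq \lambda$, its volume exceeds $(a^d-C_0a^{d-2})V$. So for large $k$, the codimension of the space of admissible sections is at most the fraction
\begin{equation}\label{eq:fraction}
\frac{C_0|J|}{a^2b}
\end{equation}
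of the full dimension. We use the two choices
\[ (a_1,b_1) = (\Theta^3,\ 2C_0\Theta^{-6}|J|), \qquad (a_2,b_2) = (\Theta^5,\ \Theta^{-4}|J|). \]
They satisfy
\begin{equation}\label{eq:parameters}
a_1a_2\delta+a_1b_2+a_2b_1 \leq C\Theta^{-1}|J|.
\end{equation}

For the first choice, \eqref{eq:fraction} equals $1/2$, so there is a non-zero admissible section $F_1$. For the second, it equals $C_0\Theta^{-6}$. Let $k\Phi$ be the fixed divisor of the linear system of admissible sections for this choice. By Theorem \ref{thm:siegel}(2), we have $\Pic(C_\xi\times S') = \Pic C_\xi\times\Pic S'$, and the second component of the class of $\Phi$ is $a_\Phi\lambda$ for some $a_\Phi \geq 0$. The sections divisible by $k\Phi$ make up at most the fraction $(1-a_\Phi/a_2)^d+o(1)$ of the full dimension as $k \to \infty$. So for large $k$, which we now fix,
\[ a_\Phi \leq 2C_0\Theta^{-6}a_2 = 2C_0\Theta^{-1}. \]
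Choose an admissible $F_2 \neq 0$ such that the common part of the divisors of $F_1$ and $F_2$ is at most $k\Phi$. After adding fibers over points of $C_\xi$ to $\Phi$, we may assume that a multiple of $\Phi$ is the divisor of a section of the same multiple of $b_\Phi H+a_\Phi\lambda$, for some $b_\Phi$. This gives $\Phi$ Green functions $\ell_{\Phi,v}$.

We spread all of this out to a family $\mathcal{C} \to \mathcal{U}$, where $\mathcal{U}$ is a smooth affine variety, finite over a dense open subset of the parameter space. Outside a closed subset of codimension two in $\mathcal{C}\times S'^\ast$, the ideal $(F_1,F_2)$ contains the ideal of $k\Phi$. Since $\dim\mathcal{C} = d$, that subset maps into a closed subset $B \subset S'^\ast\times S'^\ast$ of codimension at least two.

Put $\ell_{i,v} = -\frac{1}{k}\log\|F_i\|_v$ for $i = 1,2$, and let $\ell_{[j],v}$ be Green functions for the section $j$ of $\mathcal{C} \to \mathcal{U}$. As $\mathcal{C}\times S'^\ast$ is proper over $\mathcal{U}$, inclusions of ideals give inequalities between Green functions on the fiber over $u$, up to adelic constants of total $O(1+h(u))$. We restrict $u$ to a Zariski dense set of bounded height. Then, up to adelic constants of total $O(1)$ and for all $j \in J$,
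\begin{equation}\label{eq:sandwich}
\min\{\ell_{[j],v},\ \ell_{Z,v}\circ\gamma_j'\} \leq \min\{\ell_{1,v},\ell_{2,v}\} \leq \ell_{\Phi,v}+O(\ell_{B,v}).
\end{equation}
We add such constants to make $\ell_{1,v}$ and $\ell_{2,v}$ non-negative.

\emph{Step 3: A divisor of small self-intersection.}
Given $\alpha$, choose $u$ outside a suitable proper closed subset of $\mathcal{U}$ that depends on $\alpha$. Let $X$ be a connected component of $\ms^{-1}(C_u) \subset T'_\alpha$. It is a complete curve, \'etale over $C_u$ of some degree $D$, and $(\ms,\mt)$ maps it to $C_u\times S'$. For large $N$, our choice of $u$ can ensure the following.
\begin{enumerate}
\item[(a)] The image of $X$ is not contained in $B$, in $\Phi$, or in the divisor of $F_1F_2$. The section given by Proposition \ref{prop:generic} for $S'$ and $B$ does not vanish identically on $X$.
\item[(b)] For $x \in X$ above $j \in J$, the first non-zero coefficient of $F_1$ at $j$ does not vanish at $\mt(x)$.
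\end{enumerate}
Indeed, (a) holds because the $C_u$ have dense union. For (b), note that the points of $S'$ at which the coefficient vanishes for all $u$ form a proper closed subset, which $T'_\alpha(j)$ avoids by Lemma \ref{lem:galois}.

On $X$, the functions $\ell_{i,v}$ are Green functions for the nef bundles $\bar{M}_i = b_i\bar{H}+a_i\lb_\mt+O(1)$. Let $\bar{E}$ be the effective adelic $\Q$-divisor with Green functions $\min\{\ell_{1,v},\ell_{2,v}\}$. It is integrable, since $\bar{M}_1+\bar{M}_2-\bar{E}$ has the metric attached to a finite set of generating sections, up to constant weights. We have $\bar{H}^2 = O(D)$. So Lemma \ref{lem:iota} gives
\[ \lb_\mt\cdot\bar{H} \leq CD\log N, \qquad \lb_\mt^2 \leq C\delta D\log N \]
for large $N$. By \eqref{eq:parameters}, it follows that $\bar{M}_1\cdot\bar{M}_2 \leq C\Theta^{-1}|J|D\log N$.

The Green function of $\bar{M}_2-\bar{E}$ is non-zero only on the open set where $\ell_{1,v} < \ell_{2,v}$. On this set, $\bar{M}_1-\bar{E}$ is trivial. By \eqref{eq:pairing}, we get $(\bar{M}_1-\bar{E})\cdot(\bar{M}_2-\bar{E}) = 0$. Since $\bar{E}\cdot\bar{M}_i \geq 0$, this implies $-\bar{E}^2 \leq \bar{M}_1\cdot\bar{M}_2$.

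We restrict the inequality of Proposition \ref{prop:generic} to $X$ and intersect with $\bar{H}$. This gives $\bar{E}_B\cdot\bar{H} \leq \epsilon D\log N+O(D)$, where we may fix $\epsilon$ as small as we like. The upper bound in \eqref{eq:sandwich} now yields, for large $N$,
\begin{equation}\label{eq:EH}
\bar{E}\cdot\bar{H} \leq a_\Phi\lb_\mt\cdot\bar{H}+O(\bar{E}_B\cdot\bar{H})+O(D) \leq C\Theta^{-1}D\log N.
\end{equation}
Let $\bar{E}_0 = \bar{E}-(\deg E/D)\bar{H}$, which has degree zero. As $0 \leq \deg E/D \leq a_1\delta+b_1 \leq C|J|$, we conclude that
\begin{equation}\label{eq:Esquare}
-\bar{E}_0^2 \leq C\Theta^{-1}|J|D\log N.
\end{equation}

\emph{Step 4: The marked fibers.}
Let $x \in X$ lie above $j \in J$. By \eqref{eq:symmetry}, the point $x_0 = [\gamma_j](x)$ lies in $\ms^{-1}(t_0)$ and $\gamma_j'(\mt(x)) = \mt(x_0)$. Apply Lemma \ref{lem:radii} to $x_0$, with $Y = A_g^\ast$ and with the quotients of the $f_i$ and of the equations of $Z$ by powers of $f_0$. Since $T'_\alpha$ is the base change of $T_\alpha$ along the fixed map $\gamma_j$, we get open discs $|z_j|_v < r_v$ around $x$ in $X$ on which $\ell_{Z,v}\circ\gamma_j'\circ\mt$ is constant up to an adelic constant of total $O(1)$.

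We multiply $r_v$ by $\exp(-\ell_{Z,v}(\mt(x_0)))$, at cost $h_Z(\mt(x_0)) \leq C\log N$. We shrink further, at cost $O(1)$, so that the norm of some $f_i\circ\ms$ is non-zero and constant in the same sense, and so that $r_v \in |\Qb^\times|_v$. Then
\[ \sum_v\log(1/r_v) \leq C\log N+O(1). \]
It is essential that Lemma \ref{lem:radii} is applied at $t_0$ only, so that $C$ does not depend on $J$.

Let $\bar{x}$ be the divisor $x$ with Green functions equal to $\log(r_v/|z_j|_v)$ on these discs and to zero elsewhere. Its curvature at $v$ is a probability measure on the boundary of the disc. By \eqref{eq:pairing},
\[ \bar{x}^2 = h_{\bar{x}}(x) = -\sum_v\log(1/r_v), \qquad \bar{x}\cdot\bar{x}' \geq 0 \quad (x' \neq x), \qquad \bar{x}\cdot\bar{H} = O(1). \]
By the lower bound in \eqref{eq:sandwich}, the Green function of $\bar{E}$ is at least $\ell_{Z,v}(\mt(x_0))$ on the boundary of the disc, up to an adelic constant of total $O(1)$. By (b), the multiplicity of $E$ at $x$ is at most $\mu_j$, where $k\mu_j$ is the multiplicity of $\{j\}\times S'$ in the divisor of $F_1$. Clearly $\sum_j\mu_j \leq b_1$. The other points of $E$ have non-negative height with respect to $\bar{x}$. So \eqref{eq:pairing} and \eqref{eq:assumption} give
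\[ \bar{E}\cdot\bar{x} \geq (\eta-C\mu_j)\log N-O(1). \]

Let $\bar{O}_0 = \sum_x\bar{x}-|J|\bar{H}$, the sum being over the $|J|D$ points above $J$. It has degree zero. Summing the above estimates and using \eqref{eq:EH}, we obtain for large $N$
\begin{equation}\label{eq:Osquare}
-\bar{O}_0^2 \leq C|J|D\log N, \qquad \bar{E}_0\cdot\bar{O}_0 \geq (\eta-C\Theta^{-1})|J|D\log N.
\end{equation}

\emph{Step 5: Conclusion.}
By Theorem \ref{thm:ineq}(1), we have $(\bar{E}_0\cdot\bar{O}_0)^2 \leq \bar{E}_0^2\,\bar{O}_0^2$. Together with \eqref{eq:Esquare} and \eqref{eq:Osquare}, this gives $\eta-C\Theta^{-1} \leq C\Theta^{-1/2}$. For large $\Theta$, this is a contradiction.
\end{proof}

\section{Heights on covers}\label{sec:covers}

In this section, we prove Theorem \ref{thm:main}. We do not know that the points of $Y$ above a given $t \in \Sigma$ are conjugate. The following proposition shows that their heights are nevertheless asymptotically equal.

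\begin{prop}\label{prop:covers}
Let $Y$ be a normal projective variety with a faithful action of a finite group $\GG$, and let $\rho: Y \to S^\ast$ be an invariant morphism that is Galois with group $\GG$ on function fields. Suppose that $\GG$ is generated by the inertia groups above prime divisors of $S$. Let $L$ be a big line bundle on $Y$, metrized by generating sections. Suppose that all of this is defined over $K\Q^{\mathrm{ab}}$ and that $n$ is as in Lemma \ref{lem:galois} for $K$. Set $\bar{L}^{\mathrm{av}} = |\GG|^{-1}\sum_{\sigma\in\GG}\sigma^\ast\bar{L}$. Then, for $y \in Y(\Qb)$ above $t \in \Sigma$,
\[ h_{\bar{L}}(y) = h_{\bar{L}^{\mathrm{av}}}(y)+o(\log N(t)). \]
\end{prop}

The proof uses complete bipartite subgraphs of the Hecke graphs, which the next lemma provides.

\begin{lem}\label{lem:bipartite}
Let $m,m' \in \mathbb{N}$ and let $\alpha$ run through a sequence of primitive integral similitudes with $N(\alpha) \to \infty$. After passing to a subsequence, there are $\alpha_1,\hdots,\alpha_m,\beta_1,\hdots,\beta_{m'} \in \GSp_{2g}(\Q)^+$, depending on $\alpha$, such that $\alpha_i\beta_j^{-1} \in \Gamma\alpha\Gamma$ for all $i,j$, and
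\[ N(\alpha_i\alpha_{i'}^{-1}) \to \infty \quad (i \neq i'), \qquad N(\beta_j\beta_{j'}^{-1}) \to \infty \quad (j \neq j'). \]
\end{lem}

\begin{proof}
As $\Gamma$ is normal in $G(\Z)$, we may assume that $\alpha = a$ is as in \eqref{eq:diag}. We may also assume that $M = N/a_2^2$ either tends to infinity or is bounded.

If $M \to \infty$, set $\alpha_i = au_1^+(ni)$ and $\beta_j^{-1} = u_2^-(nj/M)$. The two copies of $\mathrm{SL}_2$ commute, so $\alpha_i\beta_j^{-1} = u_2^-(nj)\,a\,u_1^+(ni)$. Furthermore, $\alpha_i\alpha_{i'}^{-1} = u_1^+(n(i-i')/N)$. All claims follow.

If $M$ is bounded, there are prime powers $q = p^e \to \infty$ with $q^2 \mid N$. Set
\[ x_i = niN/q, \qquad y_j = nb_j/q, \qquad \alpha_i = au_1^+(x_i), \qquad \beta_j^{-1} = u_1^-(y_j). \]
Here the $b_j$ are distinct bounded integers such that all the integers $w = 1+x_iy_j$ are prime to $p$. If $p \leq m+m'$, we can take $b_j = pj$. Otherwise, each $i$ excludes at most one residue class modulo $p$, and we can choose the $b_j$ in $[1,m+m']$. The claims about levels hold because $q \to \infty$.

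At primes other than $p$, both $u_1^+(x_i)$ and $u_1^-(y_j)$ lie in the local factor of $\hat{\Gamma}$. At $p$, we use the identity
\[ \alpha_i\beta_j^{-1} = u_1^-(Ny_j/w)\cdot a\cdot\diag(w,w^{-1})\,u_1^+(x_i/w), \]
where the diagonal matrix lies in the first copy of $\mathrm{SL}_2$. The factors on either side of $a$ lie in the $p$-adic factor of $\hat{\Gamma}$. We conclude by \eqref{eq:strong}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:covers}]
The differences $h_{\bar{L}}(\sigma y)-h_{\bar{L}^{\mathrm{av}}}(y)$ sum to zero over $\sigma \in \GG$. So if the proposition is false, there are $\eta > 0$ and a sequence of points $y$ with $\rho(y) \in T_\alpha(t_0)$, $N = N(\alpha) \to \infty$, and
\begin{equation}\label{eq:biased}
h_{\bar{L}}(y) \leq h_{\bar{L}^{\mathrm{av}}}(y)-\eta\log N.
\end{equation}
By Lemma \ref{lem:galois}, every point of $T_\alpha(t_0)$ then has a lift to $Y$ that satisfies \eqref{eq:biased}.

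We will choose, in this order, a large $m$, a small radius $r$, a large $m'$, and finally $\alpha$ far out in the sequence. Take $\alpha_i$ and $\beta_j$ from Lemma \ref{lem:bipartite}. Let $T$ be the quotient of $\HH$ by $\bigcap_i\alpha_i^{-1}\Gamma\alpha_i$. The maps $p_i: T \to S$, $\tau \mapsto \alpha_i\tau$, are finite \'etale of a common degree $D$. Pulling back $Y$ along all the $p_i$ gives a $\GG^m$-cover of a dense open subset of $T$.

\emph{Step 1: This cover is connected.}
Its monodromy group surjects onto each factor, because $p_i$ is \'etale and $\GG$ is generated by inertia. Let $\mathcal{D}$ be a component of the branch divisor in $S$, and fix $s \in \mathcal{D}$. For $i' \neq i$, the map $p_{i'}$ sends $p_i^{-1}(s)$ evenly onto $T_{\alpha_{i'}\alpha_i^{-1}}(s)$, which equidistributes. So some point of $p_i^{-1}(s)$ is mapped outside the branch divisor by all $p_{i'}$ with $i' \neq i$. A loop around a component of $p_i^{-1}(\mathcal{D})$ through that point has trivial monodromy in the factors $i' \neq i$, and generates an inertia group of $\mathcal{D}$ in the $i$-th factor. The intersection of the monodromy group with the $i$-th factor is thus normal in $\GG$ and contains an inertia group for every $\mathcal{D}$. Hence it is all of $\GG$.

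Let $W$ be the normalization of the closure of the cover in $T^\ast\times Y^m$. It is irreducible, of degree $D_W = |\GG|^mD$ over $S^\ast$, and $\GG^m$ acts on it.

\emph{Step 2: The auxiliary section.}
Let $\bar{L}_i$, $\bar{L}_i^{\mathrm{av}}$, and $\lb_i$ be the pull-backs to $W$ from the $i$-th copy of $Y$. Set
\[ \bar{A} = \frac{1}{m}\sum_i(\bar{L}_i+\log N), \qquad \bar{B} = \frac{1}{m}\sum_i(\bar{L}_i^{\mathrm{av}}+\log N). \]
In this step, constants do not depend on $m$. Both $L$ and $\lambda$ are big on $Y$, and $N(\alpha_i\alpha_1^{-1}) \leq N^2$. So Lemma \ref{lem:iota} shows that each summand is at most $C(\lb_1+\log N)$. Every product of $d+1$ summands therefore lies between $0$ and $CD_W\log N$. Likewise,
\[ \bar{B}^{d+1} \geq (d+1)B^d\log N \geq C^{-1}D_W\log N. \]

Expand $\bar{A}^{d+1}$, $\bar{A}^d\cdot\bar{B}$, and $\bar{B}^{d+1}$ as averages over $(d+1)$-tuples of indices. For a tuple of distinct indices, the three terms agree, as one sees by averaging over the action of $\GG^m$. The other tuples form a proportion $O(1/m)$. So the three numbers agree up to factors $1+O(1/m)$.

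The points satisfying \eqref{eq:biased} have heights $O(\log N)$. We can therefore fix a rational $\epsilon > 0$ such that $\bar{M} = \bar{A}-(1-\epsilon)\bar{B}$ satisfies
\begin{equation}\label{eq:negative}
h_{\bar{M}}(w) \leq -\tfrac{\eta}{2}\log N
\end{equation}
whenever all $m$ coordinates of $w \in W$ lie above $T_\alpha(t_0)$ and satisfy \eqref{eq:biased}. By Theorem \ref{thm:ineq}(3), we can now fix $m$ so that $\bar{M}$ is big. There is then a non-zero section $F$ of some multiple $k\bar{M}$ with norm at most $1$ everywhere.

From now on, constants may depend on $m$, but not on $r$, $m'$, $\alpha$, or $k$.

\emph{Step 3: The section has many zeros.}
Write $t_0 = \Gamma\tau_0$ and let $\Omega \subset T$ be the image of $\bigcup_j\beta_j^{-1}\Gamma\tau_0$. Since $\alpha_i\beta_j^{-1} \in \Gamma\alpha\Gamma$, all $p_i$ map $\Omega$ into $T_\alpha(t_0)$. So each $x \in \Omega$ has a lift $w \in W$ that satisfies \eqref{eq:negative}. We claim that $F$ vanishes at $w$ to order at least $c_1k$, with $c_1 > 0$.

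Suppose that $x$ comes from $\beta_j^{-1}\Gamma\tau_0$. The quotient of $\HH$ by $\beta_j^{-1}\Gamma\beta_j\cap\bigcap_i\alpha_i^{-1}\Gamma\alpha_i$ is \'etale over $T$. Via $\beta_j$, it is a component of the $m$-fold fibered power of $\ms: T_\alpha \to S$, and $x$ comes from a point above $t_0$. We apply Lemma \ref{lem:radii} to each of the $m$ factors. This gives polydiscs $|z|_v < r_v$ that map analytically to $W$, with center $w$, such that $z$ is a system of local coordinates at $w$ and $\sum_v\log(1/r_v) \leq C\log N$.

Write $F = \left(\sum_Ic_Iz^I\right)e$, where $e$ is a Laurent monomial in the given generating sections and their translates under $\GG$. By Lemma \ref{lem:radii}(2), we may assume that $\log\|e\|_v$ is constant on the polydiscs up to an adelic constant of total $O(k)$. If $c_I \neq 0$, then Cauchy's inequality and the product formula give
\[ 0 = \sum_v\log|c_I|_v \leq |I|\sum_v\log(1/r_v)+kh_{\bar{M}}(w)+O(k). \]
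The claim follows from \eqref{eq:negative}.

\emph{Step 4: The zero estimate.}
We use a fixed invariant metric on $\HH$ and the invariant probability measures on its quotients. Let $S^\circ \subset S$ be a dense Zariski open subset over which $\rho$ is finite \'etale. Fix a compact set $\mathcal{K} \subset S^\circ$ of measure at least $1-1/(4m)$. For small $r$, the balls of radius $4r$ around points of $\mathcal{K}$ are embedded and lie in a fixed compact subset of $S^\circ$.

Let $\pi_r$ be the measure of the ball of radius $r$ around $t_0$, and choose $m' \geq 4/\pi_r$. On a common finite cover, consider the $m'$ events that $\beta_j\tau$ maps into this ball. Each has probability $\pi_r$. By Theorem \ref{thm:siegel}(1), any two of them occur together with probability $\pi_r^2+o(1)$. By the Cauchy-Schwarz inequality, their union has probability at least $3/4$ for large $N$. Hence the points of $\bigcap_ip_i^{-1}(\mathcal{K})$ within distance $r$ of $\Omega$ form a set of measure at least $1/2$ in $T$.

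Among the points of $\Omega$ within distance $r$ of $\bigcap_ip_i^{-1}(\mathcal{K})$, choose a maximal $2r$-separated subset $\Omega'$. The balls of radius $3r$ around its points cover the set just found, so $|\Omega'| \geq c_2r^{-2d}D$. The balls of radius $r$ around its points are disjoint, and they lift isomorphically to balls in $W$ around the points $w$ of Step 3.

Let $\omega_0$ be the pull-back under $p_1$ of the Fubini-Study form of an embedding of $S^\ast$ by a multiple of $\lambda$. By Lelong's inequality, the integral of $\omega_0^{d-1}$ over the divisor of $F$ inside each of these balls is at least $c_3kr^{2d-2}$. The integral over the whole divisor is a fixed multiple of $kM\cdot\lambda_1^{d-1} \leq CkD_W$. Therefore
\[ c_2c_3r^{-2} \leq C|\GG|^m. \]
This is false if $r$ was chosen small enough.
\end{proof}

We now prove Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
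Both sides of the formula are additive in $L$, and neither changes if we pull back along a surjective generically finite morphism $Y' \to Y$. So we may assume that $L$ is big and globally generated, and that $\Qb(Y)$ is Galois over $\Qb(S(3))$.

The subgroup generated by the inertia groups of divisors corresponds to a cover of $S(3)$, which is \'etale by purity. By Theorem \ref{thm:siegel}(3), it is dominated by some $S(n)$. We pass to the compositum with $\Qb(S(n))$ and choose a normal equivariant model. The Galois group $\GG$ over $S(n)$ is then generated by inertia. Let $K$ be a field of definition of these data. We replace $n$ by a multiple as in Lemma \ref{lem:galois} and $Y$ by the normalized base change, which has the same group. Proposition \ref{prop:covers} now applies. As $L$ and $L^{\mathrm{av}}$ have the same intersection number with $\lambda^{d-1}$, it suffices to prove the theorem for $L^{\mathrm{av}}$.

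Let $\mathcal{D}$ be the divisor of a non-zero section of $L$. By Theorem \ref{thm:siegel}(2), some multiple $k\rho_\ast\mathcal{D}$ is the divisor of a modular form $f$, of weight $w$ say. Outside a closed subset $Z \subset S^\ast$ of codimension at least two that contains the boundary, $\rho$ is finite and $\rho^\ast\rho_\ast\mathcal{D} = \sum_\sigma\sigma^\ast\mathcal{D}$. So the Cartier divisor
\[ k\sum_\sigma\sigma^\ast\mathcal{D}-\rho^\ast\mathrm{div}(f) \]
is supported on $\rho^{-1}(Z)$. Its intersection number with $\lambda^{d-1}$ vanishes. Its height at $y$ is $O(1+h_Z(\rho(y)))$, which is $o(\log N)$ by Theorem \ref{thm:gcd} applied to the image of $Z$ in $A_g^\ast$. In other words,
\[ k|\GG|\,L^{\mathrm{av}}\cdot\lambda^{d-1} = w\lambda^d \quad\text{on } Y, \qquad k|\GG|\,h_{L^{\mathrm{av}}}(y) = wh_\lambda(y)+o(\log N). \]
Since $h_\lambda \sim h_F \asymp \log N$, the theorem follows.
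\end{proof}

\section{Small points on multisections}\label{sec:spec}

In this section, we deduce Theorem \ref{thm:spec}. With Theorem \ref{thm:main} in hand, we can follow Silverman's argument for curves in \cite{Sil83}.

\begin{proof}[Proof of Theorem \ref{thm:spec}]
By Lemma \ref{lem:galois}, we may shrink $U$. So we assume that $U$ is smooth, affine, and quasi-finite over $A_g$, and that $\mathcal{A}$ is embedded in $\PP^r\times U$ by a symmetric line bundle that induces a multiple of the polarization. We normalize $\hat{h}$ by this embedding and let $h$ be the Weil height on $\PP^r$. By the Silverman-Tate inequality (Theorem A.1 in \cite{DGH}), there is $C$ such that
\[ |\hat{h}(P)-h(P)| \leq C(1+h_\lambda(\rho(y))) \qquad (y \in U(\Qb),\ P \in \mathcal{A}_y(\Qb)). \]

For $k \in \mathbb{N}$, choose a projective model $Y_k$ of $U$ on which both $\rho$ and the map $U \to \PP^r$ given by $k\sigma$ are morphisms. Let $L_k$ be the pull-back of $\mathcal{O}(1)$ and set $d_k = L_k\cdot\lambda^{d-1}/\lambda^d$. This is the Weil height of $k\sigma$ over the function field $\Qb(U)$, taken with respect to the ample class $\lambda$ on the normalization of $A_g^\ast$ in $\Qb(U)$ and divided by the degree of that variety. Theorem \ref{thm:main} gives $h(k\sigma(y))/h_F(\mathcal{A}_y) \to d_k$. Hence
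\[ \limsup_{N(\rho(y)) \to \infty}\left|\frac{\hat{h}(\sigma(y))}{h_F(\mathcal{A}_y)}-\frac{d_k}{k^2}\right| \leq \frac{C}{k^2}. \]
As $k \to \infty$, the quotient $d_k/k^2$ tends to the canonical height of $\sigma$ over $\Qb(U)$. This proves the limit formula.

The geometric generic fiber of $\mathcal{A}$ is simple and not defined over $\Qb$, so its trace is zero. By the Lang-N\'eron theorem (Theorem 5.4 in Chapter 6 of \cite{Lang}), the limit vanishes only if $\sigma$ is torsion.
\end{proof}

\end{document}
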